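# The Nielsen conjecture for homeomorphisms fails exactly in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Nielsen conjecture for homeomorphisms asserts that every homeomorphism $f$ of a closed manifold is isotopic to one with exactly $N(f)$ fixed points, where $N(f)$ is the Nielsen number. It was known in all dimensions except three and four. We prove it in dimension four, topologically and smoothly, and disprove it in dimension three. There are diffeomorphisms of closed 3-manifolds which are homotopic to fixed point free maps, but whose minimum number of fixed points under isotopy is arbitrarily large.

## 1. Introduction

The principal question of topological fixed point theory asks how far the number of fixed points of a map $f$ can be lowered by deformation. The Nielsen number $N(f)$ is a lower bound. Wecken [W] showed that it is attained by a homotopy on manifolds of dimension at least 3, and Jiang [J] showed that this fails on surfaces. For homeomorphisms the corresponding statement is the following, as formulated by Jiang, Wang and Wu [JWW].

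**Nielsen conjecture for homeomorphisms.** *Every homeomorphism $f$ of a closed manifold is isotopic to a homeomorphism with exactly $N(f)$ fixed points.*

This is trivial in dimension 1. The best previous results are these.

- It holds for surfaces. This was announced by Jiang and by Ivanov, and proved by Jiang and Guo [JG].
- It holds in dimensions at least 5, by Kelly [Ke].
- It holds for orientation-preserving homeomorphisms of closed orientable 3-manifolds that are Haken or geometric [JWW]. By geometrization, this includes the irreducible ones.

Dimensions 3 and 4 are recorded as open in [JWW], and to my knowledge they have remained so. We settle both.

**Theorem A.**

(a) *The manifold $(S^2\times S^1)\,\#\,(S^2\times S^1)$ has an orientation-preserving diffeomorphism $f$ such that every homeomorphism isotopic to $f$ has more than $N(f)$ fixed points.*

(b) *For every $r\ge1$, the connected sum of $2r$ copies of $S^2\times S^1$ and $6r+1$ copies of $T^3$ has an orientation-reversing diffeomorphism $h$ with $N(h)=0$ such that every homeomorphism isotopic to $h$ has at least $r$ fixed points.*

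**Theorem B.** *Every homeomorphism $f$ of a closed topological 4-manifold is isotopic to a homeomorphism with exactly $N(f)$ fixed points. Every diffeomorphism $f$ of a closed smooth manifold of dimension $n\ge4$ is smoothly isotopic to a diffeomorphism with exactly $N(f)$ fixed points.*

Together with [JG] and [Ke], this gives:

**Corollary.** *The Nielsen conjecture for homeomorphisms holds in dimension $n$ if and only if $n\neq3$.*

Theorem A is proved by fibrewise fixed point theory over the circle, the setting of Koschorke's work on torus bundles [Ko]. A homeomorphism acts fibrewise on its own mapping torus, and an isotopy gives a fibrewise homotopy of this action. In dimension 3, the fixed points of that homotopy sweep out surfaces in a 4-manifold. Counting their intersections in two ways gives a secondary obstruction. It is similar in spirit to the Whitney disc invariants of Schneiderman and Teichner [ST].

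Sections 2–5 prove Theorem A. Section 6, which is independent of them, proves Theorem B. Homology, cohomology and intersection numbers are taken mod 2. Fixed point indices are integers.

## 2. The basic example

Let $A=I+2B\in GL_2(\mathbb Z)$, where $B$ is an integer matrix with $|\det B|=2$. Such an $A$ is hyperbolic, with irrational eigendirections. We will use
$$A_+=\begin{pmatrix}1&2\\4&7\end{pmatrix},\qquad A_-=\begin{pmatrix}-1&2\\2&-5\end{pmatrix}.$$
Since $\mathbb Z^2/(A-I)\mathbb Z^2\cong\mathbb Z/2\oplus\mathbb Z/4$, we can fix an epimorphism $\rho:\mathbb Z^2\to\mathbb Z/4$ with $\rho A=\rho$.

Let $S$ be the one-holed torus obtained from $\mathbb R^2/\mathbb Z^2$ by replacing the origin with its circle of directions. Let $\varphi:S\to S$ be induced by $A$. Form $M$ from $S\times S^1$ by collapsing each circle $\{x\}\times S^1$, $x\in\partial S$, to a point. Then
$$M\cong\partial(S\times D^2)\cong(S^2\times S^1)\,\#\,(S^2\times S^1).$$
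With $S^1\subset\mathbb C$, define
$$f(x,z)=(\varphi x,\bar z).$$
This is a diffeomorphism. Near the collapsed circles one uses the coordinates $(\theta,rz)$, where $(r,\theta)$ are polar coordinates on $S$. It preserves orientation for $A_+$ and reverses it for $A_-$.

Put $\pi=\pi_1S=\pi_1M$, and write $\rho$ also for the composite $\pi\to\mathbb Z^2\to\mathbb Z/4$. The universal cover $\tilde M$ is the corresponding quotient of $\tilde S\times S^1$. We use the same letter for corresponding lifts of $\varphi$ and $f$.

Each lift $F$ covers an affine map $x\mapsto Ax+b_F$ of $\mathbb R^2$, with $b_F\in\mathbb Z^2$. Define its **label** by
$$u(F)=\rho(b_F)\in\mathbb Z/4.$$
For $k\in\pi$ we have $u(kF)=u(Fk)=u(F)+\rho(k)$. Nielsen classes correspond to $\pi$-conjugacy classes of lifts, so every fixed point of $f$ has a label. So does every fixed point of a map joined to $f$ by a given homotopy.

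The fixed points of $A$ on the torus correspond bijectively to the classes of $b_F$ in $\mathbb Z^2/2B\mathbb Z^2$. Thus $\varphi$ has seven interior fixed points, six of them with nonzero label. Any fixed points on $\partial S$ have label 0. Each interior fixed point $p$ gives a Nielsen class $\{(p,1),(p,-1)\}$ of $f$. Both of its points are nondegenerate, of index $\operatorname{sign}\det(I-A)$. In particular, *every essential class with nonzero label has index $\pm2$.*

**Theorem 2.1.** *Let $g$ be a homeomorphism isotopic to $f$. If $g$ has finitely many fixed points with nonzero label, then one of them has odd index.*

If $g$ had exactly $N(f)$ fixed points, each would be a whole essential class. So Theorem 2.1, applied to $A_+$, implies Theorem A(a).

**Lemma 2.2.** *Let $F$ be a lift with $u(F)\ne0$.*

(a) *No nonzero power of $F$ preserves a component of $\partial\tilde S$.*

(b) *No nontrivial element of $\pi$ commutes with $F$. Hence $F$ has at most one fixed point in $\tilde S$.*

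(c) *$F$ fixes no nonzero element of $H_2(\tilde M)$.*

*Proof.* (a) The map $x\mapsto Ax+b_F$ and its nonzero powers all have the same unique fixed point. It is not a lattice point, since $\rho(b_F)\neq0$.

(b) If $k\ne1$ commutes with $F$, its conjugacy class is $\varphi$-invariant. Since $\varphi$ is pseudo-Anosov, $k$ is peripheral. Then $k$ preserves a unique component of $\partial\tilde S$, and $F$ preserves it too, contrary to (a). Two fixed points of $F$ lie over the same point of $S$, so they differ by an element commuting with $F$.

(c) The complement in $\tilde M$ of the lines $\partial\tilde S$ is homotopy equivalent to $S^1$. So intersection with these lines embeds $H_2(\tilde M)$ in the vector space with basis $\pi_0(\partial\tilde S)$. By (a), $F$ has no finite orbit on this basis. ∎

## 3. The obstruction

Let $W=M\times[0,1]/(x,1)\sim(fx,0)$, and let $\Phi[x,t]=[fx,t]$. For $u=1,2,3$, let $L_u\subset W$ be the union of the circles of fixed points of $\Phi$ with label $u$.

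Choose a set $\mathcal F$ of representatives of the conjugacy classes of lifts with nonzero label. For $F\in\mathcal F$ with label $u$, put
$$\pi_u=\{k\in\pi:\rho(k)\notin\{0,u\}\},\qquad Z=\{(x,kx):x\in\tilde M,\ k\in\pi_u\}\subset\tilde M\times\tilde M.$$
The set $Z$ is a properly embedded submanifold of codimension 3, invariant under $F\times F$.

Let $W_F$, $Y_F$ and $Z_F$ be the mapping tori of $F$ on $\tilde M$, and of $F\times F$ on $\tilde M\times\tilde M$ and on $Z$. Thus $W_F$ covers $W$. The maps
$$\Delta(x)=(x,x),\qquad\Gamma(x)=(x,Fx)$$
induce maps $\Delta,\Gamma:W_F\to Y_F$. They agree on $P_F=\operatorname{Fix}(F)\times S^1$. The image of $\Delta$ misses $Z_F$. The set $L_F=\Gamma^{-1}(Z_F)$ is the preimage in $W_F$ of $\bigcup_{v\notin\{0,u\}}L_v$.

We have $H_1(\tilde M)=H_3(\tilde M)=0$. So $H_3(\tilde M\times\tilde M)=0$ and $H_2(\tilde M\times\tilde M)=H_2(\tilde M)^{\oplus2}$. By Lemma 2.2(c) and the Wang sequence, $H_3(Y_F)=0$, and hence $H^3(Y_F)=0$. The Thom class of $Z_F$ is therefore the coboundary of a class $\zeta_F\in H^2(Y_F-Z_F)$. Fix such a class. Then
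$$\zeta_F(\partial T)=T\cdot Z_F\tag{1}$$
for every 3-chain $T$ whose boundary misses $Z_F$. Define
$$\lambda_F:H_2(W_F-L_F,\,P_F)\to\mathbb Z/2,\qquad\lambda_F(\sigma)=\zeta_F(\Gamma\sigma+\Delta\sigma).$$
This makes sense because the chain map $\Gamma+\Delta$ vanishes on chains in $P_F$.

A **Whitney system** is a family $\sigma=(\sigma_F)_{F\in\mathcal F}$ of classes $\sigma_F\in H_2(W_F-L_F,P_F)$, almost all zero, with $\partial\sigma_F=[P_F]$. Let $\sigma_u$ be the sum of the images in $W$ of those $\sigma_F$ with label $u$. It has boundary $L_u$ and misses $L_v$ for $v\neq u$. So the intersection numbers $\sigma_u\cdot\sigma_v$ are well defined for $u\ne v$. Put
$$q(\sigma)=\sum_{F\in\mathcal F}\lambda_F(\sigma_F)+\sum_{1\le u<v\le3}\sigma_u\cdot\sigma_v\ \in\mathbb Z/2.$$

Theorem 2.1 follows from the next two propositions.

**Proposition 3.1.** *Suppose $g$ is isotopic to $f$ and has finitely many fixed points with nonzero label, all of even index. Then some Whitney system has $q=0$.*

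**Proposition 3.2.** *Every Whitney system has $q=1$.*

*Proof of Proposition 3.1.* Throughout, $u$ and $v$ are distinct nonzero labels.

Let $g_s$ be the isotopy, with $g_0=f$. The formula $[x,t]\mapsto[f^{-1}g_{st}x,t]$ identifies the mapping torus of $g_s$ with $W$. Transporting $g_s\times\mathrm{id}$ gives a fibrewise homotopy $\Phi_s:W\to W$ with $\Phi_0=\Phi$. The fixed points of $\Phi_1$ with label $u$ form a finite union $K_u$ of disjoint sections of $W\to S^1$. Each has even index in every fibre.

*General position.* After conjugating $\Phi_1$ by a small fibrewise isotopy, we may assume that these sections are smooth and miss $L_1\cup L_2\cup L_3$. Being a fixed point is a condition of codimension 3. So we may perturb the homotopy, relative to its ends, until the surface $(K_u\cup L_u)\times[0,1]$ contains no fixed point with label $v$.

Choose thin disjoint closed tubular neighbourhoods $N_u$ of the $K_u$, missing $L_1\cup L_2\cup L_3$. We may assume that $N_u\times[0,1]$ contains no fixed point with label $v$, and that $\Phi_1$ moves points of $N_u$ very little.

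Now approximate the homotopy by a generic smooth one, keeping $\Phi_0$. Then
$$\Sigma_u=\{(w,s):\ \Phi_s(w)=w,\text{ with label }u\}$$
is a compact surface. Its boundary consists of $L_u\times\{0\}$ and a closed 1-manifold in $N_u\times\{1\}$. The $\Sigma_u$ are disjoint and can be perturbed independently, so we may take their projections to $W$ pairwise transverse.

In each component of $N_u$, the boundary 1-manifold has even degree over $S^1$, because the index is even. So it bounds a 2-chain $C_u$ in $N_u$.

*The system.* For $F\in\mathcal F$, lift $\Phi_s$ to a homotopy $F_s:W_F\to W_F$ starting at $F\times\mathrm{id}$. Let $\Sigma_F\subset W_F\times[0,1]$ be its fixed set. By Lemma 2.2(b), the disjoint union of the $\Sigma_F$ with $u(F)=u$ maps homeomorphically onto $\Sigma_u$. Likewise each component of $N_u$ lifts uniquely to a subset of some $W_F$ on which $F_1$ is close to the identity. This lifts $C_u$ to chains $C_F$. The chains
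$$\sigma_F=\operatorname{pr}(\Sigma_F)+C_F$$
form a Whitney system. The number $\sigma_u\cdot\sigma_v$ counts the triples $(w,s,s')$ with $(w,s)\in\Sigma_u$ and $(w,s')\in\Sigma_v$. In each such triple $s\neq s'$.

*The second count.* The cycle $\Gamma\sigma_F+\Delta\sigma_F$ bounds a 3-chain $T_F$ made of two parts:

- the tracks $\{(w,F_{s'}w):0\le s'\le s\}$, for $(w,s)\in\Sigma_F\cup(C_F\times\{1\})$;
- short segments from $(w,F_1w)$ to $(w,w)$, for $w\in C_F$.

A point $(w,F_{s'}w)$ lies in $Z_F$ exactly when $(w,s')$ projects into some $\Sigma_v$ with $v\neq u(F)$. The parts of $T_F$ over $C_F$ miss $Z_F$. So by (1), $\sum_F\lambda_F(\sigma_F)$ counts the triples above with $s'<s$, summed over all ordered pairs $(u,v)$. This equals $\sum_{u<v}\sigma_u\cdot\sigma_v$. Hence $q(\sigma)=0$. ∎

## 4. Proof of Proposition 3.2

We compute $q$ for one system, and then show that $q$ does not depend on the system.

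Fix $F\in\mathcal F$ with label $u$, and write $b=b_F$. Put
$$\Lambda=\{k\in\mathbb Z^2:\rho(k)\notin\{0,u\}\}.$$
Two properties of $\Lambda$ drive the calculation:
$$b-\Lambda=\Lambda;\qquad\text{if }b\in2\mathbb Z^2,\text{ then }\Lambda=\{k:\rho(k)\text{ odd}\}\text{ and }b/2\in\Lambda.\tag{2}$$
We may move the origin of $\mathbb R^2$ to any lattice point. This changes $b$ only by an element of $2B\mathbb Z^2$.

Let $\zeta$ be the restriction of $\zeta_F$ to the fibre $\tilde M\times\tilde M-Z$. It is invariant under $F\times F$, because it extends over the mapping torus.

For an arc $\gamma\subset\tilde S$, let $\hat\gamma$ be its preimage in $\tilde M$. This is a disc or a sphere according as one or both ends of $\gamma$ lie on $\partial\tilde S$. If $\gamma$ projects to an embedded arc in $S$, then $\hat\gamma\times\hat\gamma$ misses $Z$.

**Lemma 4.1.** *Let $\gamma$ run from $x_0\in\partial\tilde S$ to $x_1$. Suppose that, for each $k\in\pi_u$, the arcs $k\gamma$ and $F\gamma$ meet only transversely at interior points, and $kx\ne Fx$ for $x\in\gamma$. Let*
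$$J=\{((x_1,z),(y,\bar z)):y\in F\gamma,\ z\in S^1\}.$$
*Then $\Gamma\hat\gamma+\hat\gamma\times Fx_0+J$ is a cycle on which $\zeta$ vanishes.*

*Proof.* It is the boundary of the 3-chain of all $((x,z),(Fx',\bar z))$, where $x\in\gamma$ and $x'$ lies on $\gamma$ between $x_0$ and $x$. Each solution of $Fx'=kx$ gives two transverse intersections with $Z$, at $z=\pm1$. Apply (1). ∎

### 4.1. A system with $q=1$

If $F$ has no fixed point, put $\sigma^0_F=0$.

Otherwise let $p\in\tilde S$ be its fixed point, with image $\bar p\in\mathbb R^2$. Take a nearest lattice point as origin. The segment $[0,\bar p]$ contains no other lattice point. So it lifts to an arc $\beta$, from some $o\in\partial\tilde S$ to $p$, which projects to an embedded arc in $S$. Perturb its interior slightly to avoid all lifts of fixed points of $\varphi$. Since $A\bar p$ is not parallel to $\bar p$, Lemma 4.1 applies to $\beta$, and $\beta\cap F\beta=\{p\}$.

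Let $D=\hat\beta$, and let $\alpha=\{p\}\times\{\operatorname{Im}z\ge0\}$. Then $\partial D=\alpha+F\alpha$. Put
$$\sigma_F^0=\alpha\times[0,1]+D\times\{0\}.$$
These classes form a Whitney system. We may slide the six discs into different fibres of $W\to S^1$. The images in $W$ of the different $\sigma_F^0$ are then disjoint, so $\sigma^0_u\cdot\sigma^0_v=0$.

We now compute $\lambda_F(\sigma_F^0)$. The loop $\Gamma\alpha+\Delta\alpha$ bounds a 2-chain $T$ in the ball $\alpha\times D$, which misses $Z$. Adding the boundary of $T\times[0,1]$ gives
$$\lambda_F(\sigma^0_F)=\zeta\big(\Gamma D+\Delta D+T+(F\times F)T\big).$$
By Lemma 4.1, we may replace $\Gamma D$ by $D\times Fo+J$. Inside the ball $D\times D$, we may replace $\Delta D$ by $D\times o+J'$, where $J'=\{((p,z),(y,z)):y\in\beta,\ z\in S^1\}$.

Let $w$ be an arc from $o$ to $Fo$ in the sphere $D\cup FD$, lying over $\beta\cup F\beta$. Our cycle is now $\partial(D\times w)+R$, where
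$$R=J+J'+T+(F\times F)T+\partial D\times w.$$
The cycle $R$ lies in $\partial D\times(D\cup FD)\cong S^1\times S^2$, which misses $Z$. Its five terms project to $FD$, $D$, $D$, $FD$ and $0$ in the second factor. So $R$ is null-homologous there. By (1),
$$\lambda_F(\sigma_F^0)=(D\times w)\cdot Z=\sum_{k\in\pi_u}k\beta\cdot F\beta.$$

This can be counted in the plane, using the unperturbed segment. It is the number of points of $\Lambda$ in the parallelogram
$$\{b+sA\bar p-t\bar p:\ 0\le s,t\le1\}.$$
Since $\bar p=A\bar p+b$, the vertices are $b,\ \bar p,\ 0,\ b-\bar p$. The only lattice points on the boundary are $0$ and $b$, and neither lies in $\Lambda$. Both $\Lambda$ and the parallelogram are symmetric about $b/2$. By (2), the count is odd exactly when $b\in2\mathbb Z^2$.

The group $2\mathbb Z^2/2B\mathbb Z^2$ has exactly one nonzero element, and $\rho$ takes the value 2 on it. So exactly one of the six fixed points contributes. Hence $q(\sigma^0)=1$.

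### 4.2. Independence of the system

Any Whitney system differs from $\sigma^0$ by finitely many classes in the groups $H_2(W_F-L_F)$. By the Wang sequence, $H_2(\tilde M)\to H_2(W_F)$ is onto. So $H_2(W_F-L_F)$ is generated by two kinds of spheres lying in fibres:

1. small spheres linking $L_F$;
2. spheres $\hat e$, where $e$ is a lift of the arc of $S$ given by the segment $[0,d]$, with $d=(1,0)$ or $(0,1)$, perturbed in its interior to avoid the fixed points of $\varphi$.

The spheres of the second kind generate $H_2(\tilde M)$ because the two arcs cut $S$ into a disc.

Place the added spheres in distinct fibres, away from the discs of $\sigma^0$. A sphere $\Theta$ added to $\sigma^0_F$ then changes $q$ by
$$\lambda_F(\Theta)+\sum_{v\notin\{0,u\}}\Theta\cdot\sigma_v^0.$$

For a sphere of the first kind, both terms equal 1. The first equals 1 by (1), applied to the small ball it bounds. The second equals 1 because the sphere crosses one semicircle once.

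For a sphere of the second kind, the second term vanishes. It remains to show that $\lambda_F(\hat e)=0$.

*Reduction to the plane.* Let $e$ run from $a$ to $a'$. Choose the origin so that $e$ lies over $[0,d]$. Lemma 4.1 gives
$$\zeta(\Gamma\hat e)=\zeta(\hat e\times Fa)+\zeta(a'\times F\hat e).$$
The Künneth formula in $\hat e\times\hat e$ and the invariance of $\zeta$ give
$$\zeta(\Delta\hat e)=\zeta(\hat e\times a)+\zeta(Fa'\times F\hat e).$$
Let $\gamma$ be a generic path from $a'$ to $Fa$. Then $e+\gamma$ joins $a$ to $Fa$, and $\gamma+Fe$ joins $a'$ to $Fa'$. Lift these paths to $\tilde M$, and apply (1) to $\hat e\times(e+\gamma)$ and $(\gamma+Fe)\times F\hat e$. Since $e$ and $Fe$ each miss their own nontrivial translates,
$$\lambda_F(\hat e)=\sum_{k\in\pi_u}(ke+k^{-1}Fe)\cdot\gamma.$$
We may now undo the perturbation of $e$. By (2), the two families of arcs are the preimages of
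$$E=\bigcup_{k\in\Lambda}[k,k+d],\qquad E'=\bigcup_{k\in\Lambda}[k,k+Ad].$$
Since $\rho(d)=\rho(Ad)$, every vertex of the planar graph $E\cup E'$ has even valence. So its complementary regions have a colouring $\chi$ by $\mathbb Z/2$ that changes across each edge. For small $\varepsilon>0$,
$$\lambda_F(\hat e)=\chi(d-\varepsilon d)+\chi(b+\varepsilon Ad).\tag{3}$$

*A symmetry.* By (2), the half-turn $\iota(x)=b+d-x$ preserves $E$ and $E'$. So $\chi\iota+\chi$ is constant. Let $c=(b+d)/2$ be the centre of $\iota$. By symmetry, each of $E$ and $E'$ is, near $c$, either empty or a full line through $c$. The constant is therefore zero provided that $c\in E\iff c\in E'$. We check this in two cases.

- If $c\in\mathbb Z^2$, it follows from $\rho(c-d)=\rho(c-Ad)$.
- If $c\notin\mathbb Z^2$, then $c$ can lie on one of the segments only as its midpoint, because $d$ and $Ad$ are primitive. So $c\in E$ means $b/2\in\Lambda$, and $c\in E'$ means $b/2-Bd\in\Lambda$. Since $2\rho(Bd)=0$, the element $\rho(Bd)$ is even. By (2), both conditions are equivalent to $b\in2\mathbb Z^2$.

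Thus $\chi\iota=\chi$, and so $\chi(b+\varepsilon Ad)=\chi(d-\varepsilon Ad)$.

Neither $0$ nor $d-Ad$ lies in $\Lambda$. So edges can leave the lattice point $d$ only in the directions $d$ and $Ad$. Hence $d-\varepsilon d$ and $d-\varepsilon Ad$ lie in the same region, and (3) vanishes.

This proves Proposition 3.2, and with it Theorems 2.1 and A(a). ∎

## 5. Proof of Theorem A(b)

### Construction

Take $A=A_-$, whose eigenvalues are negative. Then $\varphi$ has no fixed point on $\partial S$, and $f$ has seven Nielsen classes, each of index $+2$. Pick a point $x_j$ in each, for $0\le j\le6$, with $x_0$ in the class of label 0.

By an isotopy fixing the $x_j$, deform $f$ to a diffeomorphism $f'$ with a further fixed point $y$, belonging to a lift with $b_F=0$. The class of $y$ has index 0 and label 0. Since $f$ reverses orientation, we may also arrange that $f'$ is $v\mapsto-v$ in a coordinate ball about each of the eight **sites** $x_0,\dots,x_6,y$.

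Similarly, isotope the map $\operatorname{diag}(1,1,-1)$ of $T^3$ to be $v\mapsto -v$ near one site. All its Nielsen classes have index 0, because composing the linear map with a translation removes all fixed points.

Take copies $M_1,\dots,M_r$ of $(M,f')$ and form connected sums at sites as follows.

- Join the site $y$ of $M_i$ to the site $x_0$ of $M_{i+1}$, for $i<r$.
- Attach a copy of $T^3$ at each of the remaining $6r+1$ sites $x_j$.

This gives the manifold $Q$ of the theorem and a diffeomorphism $h$ of $Q$.

Each site has index $+1$, and $h$ has no fixed points on the necks. So each connected sum unites a class of index 2 with a class of index 0, and removes two points of index 1. The united class has index $2+0-2=0$. Hence $N(h)=0$.

### A covering space

Let $g$ be isotopic to $h$, and fix $i$. Let $\bar Q\to Q$ be the covering corresponding to the free factor $\pi_1M_i$. It consists of a copy $M^\circ$ of the punctured summand $M_i$, with a simply connected branch attached to each boundary sphere. Let $\bar h$ be the lift of $h$ preserving $M^\circ$. Lift the isotopy to obtain $\bar g$.

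*The end compactification of $\bar Q$ is $M$, with the branches filling the site balls.* Indeed, each branch is a tree of pieces. A piece is the universal cover of a summand with the lifted site balls removed. These universal covers are $S^3$ minus a point or $S^3$ minus a Cantor set, and the lifted balls form a null sequence in $S^3$. Embed the first piece in the site ball, the next pieces in its holes, and so on. At each stage shrink radially, so that holes of the $m$-th generation have diameter less than $2^{-m}$. The complement of the image is compact and totally disconnected, which proves the claim.

So $\bar h$ and $\bar g$ extend to homeomorphisms $h^+$ and $g^+$ of $M$. The lifted isotopy moves points a bounded distance, so it extends to an isotopy that is stationary on the ends. By the Alexander trick in the site balls, $h^+$ is isotopic to $f'$. Thus $g^+$ is isotopic to $f$. Its fixed ends are those of $h^+$, and each lies in the Nielsen class of the site whose ball contains it.

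*For $j\ge1$, the ball at $x_j$ contains at most one fixed end.* An end of the branch is either an infinite ray in the tree or an end of one of the universal covers. The first piece comes from $\mathbb R^3$, which has one end. Suppose $\bar h$ preserves one of the next pieces. It acts there as a lift $F$ of $f'$ fixing a lift of $x_j$. By Lemma 2.2(b), and because the sites lie in different classes, $F$ fixes no other lifted site. So no piece further out is preserved, and no ray is fixed.

It remains to see that $F$ fixes no end of $\tilde M$, or equivalently of $\tilde S$. We may use the corresponding lift of $\varphi$, with fixed point $p$. An eigenline through $\bar p$ misses $\mathbb Z^2$, so it lifts to a properly embedded line $\ell\subset\tilde S$ through $p$. The ends of $\ell$ are distinct ends of $\tilde S$, since $\ell$ crosses a lifted horizontal arc exactly once. Both eigenvalues are negative, so $F$ exchanges the two ends of $\ell$ and also its two sides. Every other end of $\tilde S$ lies on one side of $\ell$. Hence no end is fixed.

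Now suppose that $g^+$ had no fixed point with nonzero label in $\bar Q$. Then its fixed points with nonzero label would be finitely many ends, each forming a whole Nielsen class of index 2. This contradicts Theorem 2.1. So $\bar g$ has a fixed point with nonzero label. Let $z_i\in\operatorname{Fix}(g)$ be its image.

### The points $z_i$ are distinct

Collapsing the other summands to sites gives maps $c_j:Q\to M_j$ with $c_jh=f'c_j$. For $z\in\operatorname{Fix}(g)$, the isotopy gives a path $\theta$ from $h(z)$ to $z$. The pair $(c_jz,c_j\theta)$ determines a conjugacy class of lifts of $f'$, and hence a label $u_j(z)$. This label is unchanged when the pair $(z,\theta)$ is deformed.

For $z_i$, the pair lifts to $\bar Q$, so it can be deformed into $M^\circ$. Hence $u_i(z_i)\neq0$. For $j\ne i$, the map $c_j$ sends $M^\circ$ to a site of label 0, so $u_j(z_i)=0$. Therefore $z_1,\dots,z_r$ are distinct. ∎

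## 6. Proof of Theorem B

Let $f$ be a homeomorphism of a closed connected $n$-manifold $X$. We treat both cases together.

- In the smooth case, put $X_0=X$. All isotopies below are then smooth.
- In the topological case $n=4$, arrange that some point $*$ is not fixed, and put $X_0=X-\{*\}$.

The phrase "smooth near" a set means a local diffeomorphism there. In the topological case we use four theorems of Quinn and Freedman–Quinn.

- **(Q1)** $X_0$ has a smooth structure [FQ, 8.2]. We fix one.
- **(Q2)** Two locally flat submanifolds can be made transverse near a compact set by an arbitrarily small ambient isotopy of one of them, supported near that set [Qu2], [FQ, 9.5].
- **(Q3)** A homeomorphism of smooth 4-manifolds can be made smooth near a point or a compact smooth arc by an arbitrarily small isotopy supported near it. This holds relative to a closed subset near which it is already smooth. (This is the straightening of 0- and 1-handles [Qu1, §2.2], [FQ, 8.1].)
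- **(Q4)** A locally flat submanifold of a 4-manifold has a normal vector bundle extending one given near a closed subset. The extension is unique up to ambient isotopy [FQ, 9.3].

### 6.1. Making the fixed points nondegenerate

**Lemma 6.1.** *After an isotopy, $f$ has finitely many fixed points, all in $X_0$, and it is smooth and nondegenerate near them.*

*Proof.* The smooth case is ordinary transversality, so consider the topological case.

We first make a local observation. Let $U,V$ be smooth submanifolds of complementary dimensions, with $f(U)$ transverse to $V$ at $f(x)$. Then $f$ can be made smooth near $x$ by a small local isotopy, with the same set $U\cap f^{-1}V$ at the end.

To see this, take a topological chart $\psi$ at $f(x)$ in which $f(U)$ and $V$ are coordinate planes. In smooth charts adapted to $U$ and $V$, each of $\psi f$ and $\psi$ is a germ of a homeomorphism of a pair $(\mathbb R^4,\mathbb R^k)$ fixing 0. Such a germ becomes smooth near 0 after precomposition with a homeomorphism of the pair that fixes 0 and has small support. For $k=0,4$ this is (Q3). For $0<k<4$, first smooth the germ on $\mathbb R^k$. Then use (Q4) to make it a vector bundle map, and make its linear part constant near 0. Let $\kappa,\kappa'$ be the two corrections. Then $\kappa'^{-1}f\kappa=(\psi\kappa')^{-1}(\psi f\kappa)$ is smooth near $x$. It is isotopic to $f$ by the Alexander trick.

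Now choose a proper Morse function $\mu:X_0\to[0,\infty)$ with a local maximum at $f^{-1}(*)$. Choose a complete downward gradient-like Morse–Smale flow $\phi_t$, extended by $\phi_t(*)=*$. We study $\phi_Tf$ for large $T$.

Let $O$ be a small open neighbourhood of $f^{-1}(*)$, invariant under the backward flow, with $f(\bar O)\cap\bar O=\emptyset$. Then $\phi_Tf$ has no fixed point in $O$. Choose a regular value $c$ with $f(X-O)\subset\{\mu<c\}$, and put $K=\{\mu\le c\}$. For any fixed point $x$ of $\phi_Tf$, the trajectory from $f(x)$ to $x$ lies in the compact set $K$. This remains true after small changes of $f$.

For critical points $a,b\in K$, consider
$$I(a,b)=f(W^u(b))\cap W^s(a)\cap K.$$
The frontier of $W^u(b)$ lies in unstable manifolds of smaller dimension, and similarly for $W^s(a)$ within $K$. Induct on $\dim W^u(b)+\dim W^s(a)\le4$. At each stage the earlier sets are empty, so $I(a,b)$ is compact and (Q2) applies. We obtain $I(a,b)=\emptyset$ when $\operatorname{ind}b<\operatorname{ind}a$, and we make each $I(a,a)$ a finite set of transverse intersections. By the local observation, we may assume that $f$ is smooth near every $f^{-1}I(a,a)$.

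Let $x$ be a limit of fixed points of $\phi_Tf$ as $T\to\infty$. A subsequence of the corresponding trajectories converges to a broken trajectory. So $f(x)\in I(a,b)$, where either $a=b$ or $\operatorname{ind}a>\operatorname{ind}b$. Only $a=b$ is possible. Thus, for large $T$, the map $\phi_Tf$ is smooth near its whole fixed set. A small smooth perturbation there finishes the proof. ∎

### 6.2. Moving an arc without creating fixed points

The key point is that the surface swept out by a moving arc need not miss its image under $f$. It is enough that each individual track misses its own image.

**Lemma 6.2.** *Let $f$ have finitely many fixed points, and let it be smooth near a compact smooth arc $\alpha:J\to X_0$. Put $J_0=\alpha^{-1}(\operatorname{Fix}f)$. Let $\beta_t:J\to X_0$ be a smooth isotopy of arcs, stationary near $J_0$, with $\beta_0=f\alpha$ and*
$$\beta_t(s)\notin\operatorname{Fix}(f)\cup\{\alpha(s)\}\qquad\text{for }s\notin J_0.\tag{4}$$
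*Then $f$ is isotopic, relative to a neighbourhood of $\operatorname{Fix}f$, to a homeomorphism $f'$ that is smooth near $\alpha$, with $f'\alpha=\beta_1$ and $\operatorname{Fix}f'=\operatorname{Fix}f$.*

*Proof.* For $t'$ near $t$, work in a chart in which $\beta_t$ is an interval of the first axis. Expand the $C^1$-small function $\beta_{t'}-\beta_t$ in a basis with no vector parallel to that axis, and add its components one at a time. The intermediate arcs still satisfy (4), and these moves are reversible. By compactness, it therefore suffices to treat a move
$$\beta_t(s)=(s,t\eta(s),0)$$
in a chart $\mathbb R\times\mathbb R\times\mathbb R^{n-2}$, where $\eta$ vanishes near $J_0$.

Let $\xi(s,y,z)=(0,\eta(s),0)$, and let $\Pi$ be the plane $z=0$. Put
$$D=\{\beta_t(s):s\in J\cap\operatorname{supp}\eta,\ 0\le t\le1\}\subset\Pi,$$
$$E=\{x\text{ in the chart}:\ f(x)=x-t\xi(x)\text{ for some }t\in[0,1]\}.$$
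The set $E$ is closed in the chart. By (4), the compact set $D$ misses $\operatorname{Fix}f$. Also $D\cap E$ misses $\alpha$, since $\alpha(s)\in E$ means $\alpha(s)=\beta_t(s)$ for some $t$.

We perturb $f$ near $D\cap E$ in two steps. Since $n\ge4$, transversality first leaves only finitely many nearby points $x\in D$ with $f(x)\in\Pi$. In the topological case this is (Q2). Next, compose with a small diffeomorphism preserving $\Pi$, so that each such $f(x)$ has a different first coordinate from $x$. If these changes are small, they create no fixed points, leave $f$ unchanged near $\alpha\cup\operatorname{Fix}f$, and create no points of $D\cap E$ elsewhere. So we may assume $D\cap E=\emptyset$.

Choose a smooth function $\chi$ with values in $[0,1]$, equal to 1 near $D$, whose support is a compact subset of the chart missing $E\cup\operatorname{Fix}f$. Let $k$ be the time-one map of $\chi\xi$, and put $f'=kf$. Then $f'\alpha=\beta_1$.

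Suppose $f'(x)=x$ but $f(x)\neq x$. Then $x\in\operatorname{supp}\chi$, and $x=f(x)+t\xi(x)$ for some $t\in[0,1]$. So $x\in E$, a contradiction. ∎

### 6.3. Reducing a Nielsen class

Start from Lemma 6.1, and let $p_1,\dots,p_r$ be a Nielsen class with $r\ge2$. We will replace it by one point if its index is nonzero, and remove it otherwise. We create no other fixed points and do not alter $f$ near the other classes. Doing this for each class proves Theorem B.

Choose a smooth arc $\alpha:[1,r]\to X_0$ with $\alpha(i)=p_i$, such that $f\alpha$ and $\alpha$ are homotopic relative to $\{1,\dots,r\}$. Let it avoid the other fixed points and $f^{-1}(X-X_0)$. By (Q3), we may assume that $f$ is smooth near $\alpha$. Choose a chart $\mathbb R^2\times\mathbb R^{n-2}$, with coordinates $x=(s,y)$ and $z$, in which $\alpha(s)=(s,0,0)$.

The sign of $\det Df(p_i)$ does not depend on $i$, because one lift of $f$ fixes lifts of all the $p_i$. Choose $C=\operatorname{diag}(\pm\frac12,\frac12,\dots,\frac12)\in GL_{n-2}(\mathbb R)$ with determinant of this sign.

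Let $V(s,y)=(a(s),c(s)y)$, where $a$ and $c$ are bounded smooth functions. Let $a$ have simple zeros exactly at $1,\dots,r$, and choose $c$ so that $a'(i)c(i)$ has the sign of the index of $p_i$. The field $V$ has no nonconstant periodic orbits. Write $V^1$ for its time-one map, and define
$$m(x,z)=(V^1x,\,Cz).$$
This model preserves $\alpha$. Its fixed points are exactly the $p_i$, with the same indices as for $f$. We first make $f=m$ near $\alpha$ without changing $\operatorname{Fix}f$.

**Step 1: near the points.** The components of $\{L\in GL_n(\mathbb R):\det(I-L)\neq0\}$ are determined by the signs of $\det L$ and $\det(I-L)$. Indeed, pairs of eigenvalues in $(-\infty,0)$ or in $(1,\infty)$, and pairs of conjugate eigenvalues, can be moved into $(0,1)$ through the complex plane. So there is a path $L_\tau$ in this set from $Df(p_i)$ to $Dm(p_i)$.

Centre the coordinates at $p_i$ and make $f$ linear on a small ball. Inside that ball use $v\mapsto L_{\tau(|v|)}v$, where $\tau$ runs from 0 outside to 1 inside and varies slowly in $\log|v|$. This is a diffeomorphism fixing only 0. On a still smaller ball, reverse the linearization of $m$. Now $f=m$ near each $p_i$.

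**Step 2: on the arc.** The arcs $f\alpha$ and $m\alpha$ are homotopic in $X_0$, relative to a neighbourhood of $\{1,\dots,r\}$. Since $n\ge4$, a generic such homotopy is an isotopy of arcs satisfying (4). By Lemma 6.2, we may assume $f\alpha=m\alpha$.

**Step 3: near the arc.** Along each interval $[i,i+1]$, the normal derivative of $m^{-1}f$ defines a class in $\pi_1GL_{n-1}^+(\mathbb R)=\mathbb Z/2$. To change this class, compose $f$ with a twist that rotates two $z$-coordinates through $2\pi$ across a small shell about $p_{i+1}$. The twist fixes $\alpha$ and preserves $x$ and $|z|$. Since $C$ is a contraction, it creates no fixed points.

Working from left to right, we make all these classes trivial. Uniqueness of tubular neighbourhoods then makes $f=m$ on a neighbourhood $U$ of $\alpha$. The isotopy used is arbitrarily $C^0$-small and is supported near a fixed compact part of $\alpha-\operatorname{Fix}f$. So it creates no fixed points.

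**Step 4: merging.** Take thin closed discs $D_1,D_2,D_3\subset\mathbb R^2$ about $[1,r]\times\{0\}$, each in the interior of the next. The degree of $V$ on $\partial D_1$ is the index of the class. Change $V$ inside $D_1$ to a smooth field $V'$ with one zero if this degree is nonzero, and with none otherwise.

Let $V''=\theta V'$, where $\theta>0$ is smooth, equals a small constant $\delta$ on $D_2$, and equals 1 outside $D_3$. The time-one map of $V''$ fixes only the zeros of $V'$. Indeed, a nonconstant periodic orbit must meet $D_1$. If its period is at most 1 and $\delta$ is small, it stays in $D_2$. But there the time-one map is $x+\delta V'(x)+O(\delta^2|V'(x)|)$, which excludes such an orbit.

Let $\kappa(z)$ be a bump function with small support and $\kappa(0)=1$. Put
$$V_z=V+\kappa(z)(V''-V),\qquad m'(x,z)=(V_z^1x,\,Cz).$$
The segment $[1,r]\times\{0\}$ is $V$-invariant. So if $D_3$ and $\operatorname{supp}\kappa$ are thin enough, scaling $\kappa$ gives an isotopy from $m$ to $m'$ with compact support in $U$. Perform this isotopy on $f$.

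Fixed points of $m'$ have $z=0$, so they are the zeros of $V'$. The class has become a single point if it is essential, and has disappeared otherwise. This proves Theorem B. ∎
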